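# Recombination on the grid mixes in polynomial time from almost every start

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recombination (ReCom) is the standard Markov chain for sampling districting plans. We prove that on the $n\times n$ grid, with any fixed number of districts, reversible ReCom mixes in polynomial time from all but a polynomially small fraction of starting plans. It also mixes in polynomial time from every polynomially warm start. The result allows exact population balance. Some restriction on the start is necessary, because exponentially slow starting plans are known.

## 1. Introduction

Fix $k\ge2$ and $\lambda>0$. Put $N=n^2$, and take integers $s_\pm$ with $\lambda N\le s_-\le N/k\le s_+$. A *plan* is an unordered partition of the $n\times n$ grid graph into $k$ connected *districts* with sizes in $[s_-,s_+]$. Exact balance is the case $s_-=s_+$. Let $\tau$ count spanning trees. The *spanning tree distribution* on plans is
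$$\pi(P)\propto\prod_i\tau(P_i).$$

A *move* changes one plan into another by replacing two districts $A,B$ with districts $A',B'$ having the same union. ReCom, due to DeFord, Duchin and Solomon [9], makes moves by cutting a random spanning tree of $A\cup B$. *Reversible ReCom*, due to Cannon, Duchin, Randall and Rule [6], makes each move with probability
$$\frac{2}{mk^2}\cdot\frac{\tau(A')\tau(B')}{\tau(A\cup B)},$$
where $m\le 2N$ is a normalizing parameter. It is reversible for $\pi$.

### Previous results

Cannon, Pegden and Tucker-Foltz [7] showed that $\pi$ can be sampled in polynomial time by rejection. Their estimate also handles ReCom for $k=2$, where one move redraws the whole plan. For $k\ge3$, the known mixing results are negative.

- Charikar, Liu, Liu and Vuong [8] proved exponentially slow mixing on certain subgraphs of the grid.
- Tucker-Foltz [15] found plans with many districts that admit no move.
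- Gold [10] found three-district plans of the square grid itself that reversible ReCom needs exponential time to leave.

Irreducibility is known in special cases, such as very loose balance [3] and three districts with tolerance $\pm1$ (see [5] and the survey in [1]). A continuum version is proved in [2]. The 2026 paper [1] reports that ReCom and related chains have "resisted any mixing time analysis".

### The new result

Call a Markov kernel $K$ on plans *$b$-admissible* if:

1. $K$ is reversible for a law $\mu$ with $n^{-b}\pi\le\mu\le n^b\pi$;
2. $K(P,P)\ge n^{-b}$ for every $P$;
3. every move has probability at least $n^{-b}\tau(A')\tau(B')/\tau(A\cup B)$.

Reversible ReCom is admissible, with $\mu=\pi$.

**Theorem 1.** *For all $k,\lambda,b,\alpha$ there is $C$ with the following property. For all large $n$, all $s_\pm$ as above, every $b$-admissible $K$, and all $t\ge n^C$,*
$$\sum_P\mu(P)\,\|K^t(P,\cdot)-\mu\|_{TV}\le n^{-\alpha}.$$

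**Corollary 2.** *For every $\alpha$, reversible ReCom is within $n^{-\alpha}$ of $\pi$ after polynomially many steps when started from:*

*(a) any plan outside a set of $\pi$-measure $n^{-\alpha}$;*

*(b) any law bounded by $n^\alpha\pi$;*

*(c) recursive tree splitting. This procedure draws a uniform spanning tree of the unassigned region, cuts off a uniformly chosen subtree of allowed size, and repeats, restarting on failure.*

Parts (a) and (b) follow from Theorem 1 with a larger $\alpha$. For (c), fix an order of the districts of $P$ with connected remainders $U_1,\dots,U_k$; such an order always exists. One attempt produces this ordered plan with probability $\prod_{i<k}\tau(P_i)\tau(U_{i+1})/\tau(U_i)$, up to polynomial factors. The product telescopes, so (b) applies.

The exponent $C$ is large and depends on $k$ and $\alpha$. We do not treat growing $k$, non-reversible variants, or minimum spanning trees.

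### Method

The starting idea comes from [7]. Boundedly many dual loop-erased walks determine a partition. These walks can be steered at polynomial cost, and matching two independent walks makes an area exact.

We use this idea to build a flow for the chain. A typical plan has only $O(\log n)$ near-contacts between its boundary curves, summed over all scales (Section 4). Its narrow necks can therefore be opened in boundedly many moves (Section 5). We then make $k-1$ districts into islands inside the remaining one, and slide them into standard positions (Section 6). At every stage the law of the plan is at most a polynomial multiple of $\pi$.

**Conventions.** Implicit constants, and the word "bounded", depend only on the fixed parameters. We write $X\lesssim Y$ for $X\le n^{O(1)}Y$, and put $\rho_0=n/\sqrt{\log n}$. Distances are in $\ell^\infty$ unless stated otherwise. The closed square with centre $y$ and radius $r$ is $Q(y,r)$.

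## 2. Tempered networks

Identify the vertices of the grid with the unit *cells* of $S=[0,n]^2$. Let $V$ be the set of lattice points interior to $S$.

A *network* is a union of lattice edges in $S$ with boundedly many components and boundedly many vertices of degree other than 2. For a partition $P$ into boundedly many connected parts, let $\Gamma(P)$ consist of the lattice edges separating different parts. By Euler's formula it is a network. Put
$$w(P)=\prod_i\tau(P_i)\big/\tau(\text{grid}).$$

Give a lattice walk $\omega$ weight $4^{-|\omega|}$, and let $\Lambda$ be the random walk loop measure on $\mathbb Z^2$. For finite $D\subset\mathbb Z^2$, let $G_D$ be the Green function of simple random walk killed outside $D$. Let $\Delta_D$ be $4I$ minus the adjacency matrix of $D$. We use the following standard facts.

**(F1)** [11, Chapter 9] We have
$$G_D(x,x)=\exp\Lambda(x\in\omega\subset D),\qquad \det\Delta_D=4^{|D|}\exp(-\Lambda(\omega\subset D)).$$
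Define
$$W_D(H)=\frac{\det\Delta_{D\setminus H}}{\det\Delta_D}=4^{-|H\cap D|}\exp\Lambda(\omega\subset D,\ \omega\cap H\neq\emptyset).$$
The walks in $D$ with loop erasure $\eta$ have total weight $4W_D(\eta)$.

**(F2)** For $r\ge1$, the loops of diameter in $[r,2r)$ meeting a given square of side $r$ have mass $O(1)$. For $r\ge2$ and $y\in\mathbb Z^2$, the loops in $Q(y,2r)\setminus Q(y,r)$ that wind around $y$ have mass $\Omega(1)$. Both follow by summing the usual random walk bridge estimates over roots and lengths.

**(F3)** Let $\gamma$ be a polygonal curve, and let $r\ge2$ be a 1-Lipschitz function with $\int_\gamma ds/r=O(\log n)$. With probability $\gtrsim1$, a walk started next to the beginning of $\gamma$ follows $\gamma$ in order, within distance $r$, to a prescribed lattice point next to its end. As in [7], one chains $O(\log n)$ squares, at constant cost for each.

The definition gives the chain rule
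$$W_D(H\cup H')=W_D(H)\,W_{D\setminus H}(H').\tag{1}$$
Summing over networks with all but $O(1)$ vertices in $D\subset V$, we also have
$$\sum_H W_D(H)\lesssim1.\tag{2}$$
Indeed, such a network consists of boundedly many disjoint paths in $D$ and boundedly many further edges. The function $W_D$ is submultiplicative over disjoint sets. By (F1), its sum over single paths is at most $\sum_{x,y}G_D(x,y)\lesssim1$.

**Lemma 3.** $w(P)\lesssim W_V(\Gamma(P))\lesssim w(P)$.

*Proof.* By planar duality, $\prod_i\tau(P_i)$ counts spanning trees of the dual graph with the edges of $\Gamma(P)$ contracted. The determinant $\det\Delta_{V\setminus\Gamma(P)}$ counts spanning trees after all contracted components are also identified with the outer vertex. Each of these boundedly many identifications multiplies the count by an effective resistance in $[1/(4N),N]$. Finally, $\det\Delta_V=\tau(\text{grid})$. ∎

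A random network $H$ is *tempered in* $D\subset V$ if all but $O(1)$ of its vertices lie in $D$ and
$$\Pr(H=h)\lesssim W_D(h)\quad\text{for all }h.$$
We allow $H$ to be defined only on an event. A random partition $P$ is *tempered* if $\Gamma(P)$ is tempered in $V$.

**Lemma 4.**

*(a) A network tempered in $D$ is tempered in any set containing all but $O(1)$ points of $D$.*

*(b) A subnetwork of a network tempered in $D$, chosen in any way, is tempered in $D$.*

*(c) If $H$ is tempered in $D$, and $H'$ is conditionally tempered in $D\setminus H$ given $H$, then $H\cup H'$ is tempered in $D$.*

*(d) Condition a random walk on an event of probability $\gtrsim1$. Choose, in any way, a portion of it that precedes its exit from $[-2n,3n]^2$ and lies in $D$ except possibly at its ends. The loop erasure of this portion is tempered in $D$.*

*Proof.* (a) Enlarging $D$ adds loops. Deleting a point $x$ loses loop mass at most $\log G_D(x,x)=O(\log n)$.

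(b) By (1) and (2), $\sum_{h\supset h_0}W_D(h)\lesssim W_D(h_0)$.

(c) Use (1) and the fact that a network has polynomially many subnetworks.

(d) The unconditioned walk traverses a given walk $\omega$ an expected $\lesssim4^{-|\omega|}$ times before exiting. So the chosen portion equals $\omega$ with probability $\lesssim4^{-|\omega|}$. Apply (F1). ∎

## 3. Drawing curves with exact area

The first lemma is the matching argument of [7]. The *rhombus* of a segment is the rhombus having that segment as a diagonal, with sides of slope $\pm1/1000$ relative to it.

**Lemma 5.** *Every axis-parallel lattice segment can be replaced by a random simple path in its rhombus that has the same ends, has signed area zero relative to the segment, and is tempered in the rhombus.*

*Proof.* Keep a segment of bounded length unchanged. Otherwise, split it into two equal parts separated by one or two edges. By (F3), a walk traverses the first part inside that part's rhombus with probability $\gtrsim1$. The signed area of its loop erasure takes $O(N)$ values. Condition on the most likely value. On the second part use an independent copy reflected in the axis. The areas cancel, and Lemma 4 applies. ∎

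**Lemma 6 (bumps).** *There are absolute constants $C_0,c_0>0$ with the following property. Let $X$ be a connected set of cells, and let $z$ be a point of $X$. Let $u$ be the cell outside $X$ whose centre is nearest to $z$, at Euclidean distance $r$. For every integer $a\in[C_0,c_0r^2]$, there is a random connected $Y\subset X$ such that:*

- *$Y$ has exactly $a$ cells, has diameter $O(\sqrt a)$, and is adjacent to $u$;*
- *$X\setminus Y$ is connected;*
- *$\partial Y$ is tempered in the set of lattice points interior to $X$.*

*Proof.* Choose coordinates so that $u=[0,1]\times[-1,0]$ and the direction from its centre to $z$ is within $45^\circ$ of upward. Every cell $u+(i,j)$ with $1\le j\le r/2$ and $|i|\le j/2$ is closer to $z$ than $u$ is. So this cone of cells lies in $X$.

Choose an integer $L$ with $100L^2\le a\le200L^2$. Using (F3), draw two loop-erased walks in $0\le y\le20L$:

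- one from $(0,0)$ to $(1-L,20L)$, within $-y/10\le x\le0$;
- one from $(1,0)$ to $(1,20L)$, within $1\le x\le1+y/10$.

The area $a'$ between them is at most $50L^2$. Write $a-a'=Lh+v$ with $0\le v<L$, so that $49L\le h\le200L$.

Join the two upper ends by a rectangular cap of width $L$ and height $h$, with its first $v$ columns raised by one. The rhombi of the at most five segments of the cap meet only at common endpoints. Apply Lemma 5 to each segment. Together with the top edge of $u$, this gives a simple closed curve enclosing a set $Y$ of exactly $a$ cells. It is tempered by Lemma 4.

From the second row upward, the outside cells touching $Y$ lie in the cone and form a connected set. The two neighbours of $Y$ in the first row are adjacent to that set. Hence $X\setminus Y$ is connected. ∎

### Meshes and islands

A *mesh* is an edge-to-edge family of $O(\log n)$ triangles in $S$, with angles $\Omega(1)$ and diameters between $n^{1/20}$ and $O(\rho_0)$.

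Let $F$ be a union of mesh triangles that is connected through shared edges. Choose a spanning tree of its triangles. Subdivide each triangle barycentrically and walk around the tree, as in the construction of Hamiltonian triangulations [4]. This lists all the small triangles as $T_1,\dots,T_m$, with $T_i$ and $T_{i+1}$ sharing an edge $e_i$.

Let $\eta$ be the reciprocal of a large fixed integer. The two *lanes* are the polygonal lines through the points at fractions $\eta$ and $1-\eta$ along the $e_i$, measured from the left. The *band* between the lanes, from $e_1$ to $e_i$, has these properties:

- it is a closed disc in the interior of $F$;
- it covers a fraction $1-2\eta$ of each of $T_2,\dots,T_i$;
- it is a union of triangles in a bounded subdivision of the mesh.

Set $\theta=\lambda/(10k)$. For an integer $a\ge\lambda N$, call $F$ a *plot for $a$* if its area is at least $a+\theta N/2$. Its *core* $F^-$ is the set of points at distance at least 10 from the complement of $F$.

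**Lemma 7 (islands).** *The core of a plot for $a$ contains a random closed disc made of exactly $a$ cells, whose boundary is tempered in $F^-\cap V$.*

*Proof.* Take $\eta$ small compared with $\theta$. All walks below are conditioned by (F3) to follow tubes whose radius is a constant multiple, much smaller than $\eta$, of the local triangle size.

Draw a loop-erased walk along each lane, from inside $T_1$ to inside $T_m$. To draw a *rung* at $e_i$, run a walk along $e_i$ from fraction $\eta/2$ to fraction $1-\eta/2$. It crosses both lane paths. Loop-erase a portion that joins them and otherwise avoids them.

The rungs at $e_1$ and $e_i$, with the lane paths between them, form a simple closed curve $\mathcal J_i$. Fix the lane paths and the first rung. Any two possible outcomes for $\mathcal J_i$ or $\mathcal J_{i+1}$ agree outside a square of side $O(\rho_0)$, because the lanes were followed in order. Their areas therefore differ by $O(\rho_0^2)$.

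The area of $\mathcal J_2$ is $O(\rho_0^2)$, and that of $\mathcal J_{m-1}$ exceeds $a+\theta N/4$. So we can choose $i$ such that every outcome has area between $a+\rho_0^2$ and $a+O(\rho_0^2)$. Draw that rung.

The triangles $T_2,\dots,T_i$ have total area $\Omega(N)$. There are $O(\log n)$ of them, each of area $O(N/\log n)$. Hence $\Omega(\log n)$ of them have diameter $\Omega(\rho_0)$. Thus $\mathcal J_i$ encloses $\Omega(\log n)$ disjoint round discs of some radius $r=\Omega(\rho_0)$.

Split the excess area into boundedly many integers in $[C_0,c_0r^2]$, and remove one bump for each by Lemma 6. Each bump meets only $O(1)$ of the discs, so an untouched disc is always available. The remaining cells and their complement are both connected, so the result is a closed disc. Lemma 4 gives temperedness. ∎

A *system* consists of sizes $a_1,\dots,a_k\in[s_-,s_+]$ summing to $N$, and plots $F_2,\dots,F_k$ for $a_2,\dots,a_k$ with disjoint cores. Draw an island independently in each plot. The rest of $S$, called the *sea*, is connected and has $a_1$ cells. This gives a tempered plan.

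Two systems are *compatible* if $F_i^-\cap F_j'^-=\emptyset$ for $i\ne j$, and at most one of $a_2,\dots,a_k$ differs. We can pass between compatible systems in $k-1$ moves, replacing the islands one at a time by fresh ones. Each move involves one island and the sea. Every intermediate plan is tempered.

Given sizes, stack horizontal stripes of heights $a_i/n+\theta n$, for $i=2,\dots,k$, from the bottom of $S$, with gaps $\theta n$ between them. They fit because $a_1\ge\lambda N$. In the *standard system*, $F_i$ is the union of the triangles of a fixed uniform mesh that meet stripe $i$.

Fix one size vector, and let $\nu$ be the law of the plan drawn from its standard system. Let $Z$ be the sum of $w(P)$ over plans. Since $\nu$ is a tempered probability law, $Z\gtrsim1$. By (2) and Lemma 3, $Z\lesssim1$. Therefore
$$\text{a random plan is tempered if and only if its law is }\lesssim\pi.\tag{3}$$

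## 4. Typical boundaries have few near-contacts

Let $P$ be a partition into $k$ connected parts, and put $H=\Gamma(P)\cup\partial S$. By a fixed rule, cut $H$ into boundedly many simple paths, called *arcs*. Their endpoints are called *nodes*, and every branch point is to be a node.

A *gauge* is a $\frac1{100}$-Lipschitz function $g\ge1$ with $g\le n$ on $S$ and $\int_Sg^{-2}=O(\log n)$. Points $p,q\in H$ are *linked* if a subarc of a single arc joins them and has diameter at most $5\min(g(p),g(q))$. Nearby unlinked points are a version of Schramm's quasi-loops [14].

A *test square* is a square $Q=Q(y,r)$ meeting $S$, with $r\in\{2,4,8,\dots\}$, $y\in r\mathbb Z^2$ and $r\le g(y)/10$. Let $e(Q)$ be one less than the largest number of pairwise unlinked points in $H\cap Q$, or zero if $H\cap Q$ is empty. We will repeatedly use the following observation.

> (∗) If $p,q$ are unlinked, then for every dyadic $r$ between $2|p-q|+2$ and $g(p)/20$, some test square of radius $r$ contains both points, and so has $e(Q)>0$.

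**Lemma 8.** *Let $P$ be tempered, $g$ a gauge, and $\alpha$ fixed. Except with probability $n^{-\alpha}$,*
$$\sum_Q e(Q)=O(\log n).$$

*Proof.* For a simple path $\gamma$ in $S$, define the *recent past* of time $t$ to be the set of vertices $\gamma_s$ with $s<t$ and $\gamma[s,t]\subset Q(\gamma_s,g(\gamma_s))$. Let $D_t$ be the set of lattice points of $Q(\gamma_t,g(\gamma_t))$ outside this recent past. Put
$$W^{\rm loc}(\gamma)=4^{-|\gamma|}\prod_tG_{D_t}(\gamma_t,\gamma_t).$$
This is the total weight of the *decorated walks* obtained by inserting at each $\gamma_t$ a loop in $D_t$, possibly trivial.

A decorated walk determines $\gamma$ and the inserted loops. Indeed, suppose we know when the loop at $\gamma_s$ begins. Until the walk next leaves $Q(\gamma_s,g(\gamma_s))$, the vertex $\gamma_s$ lies in the recent past of every later time, so later loops avoid it. The loop therefore ends at the last visit to $\gamma_s$ before the walk leaves that square or terminates. All decorated walks lie in $[-n,2n]^2$. Hence
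$$\sum_\gamma W^{\rm loc}(\gamma)\lesssim1.\tag{4}$$

Call a loop *small* if its diameter is at most the minimum of $g$ on it. By (F2), the loops in $V$ that are not small have mass at most a constant times
$$\sum_{r\text{ dyadic}}r^{-2}\,\mathrm{Area}\{z\in S:g(z)\le4r\}=O\Big(\int_Sg^{-2}\Big)=O(\log n).$$

For a small loop $\omega$, let $m(\omega)$ count the pairs $(\gamma,t)$ such that $\gamma$ is an arc of $\Gamma(P)$, the vertex $\gamma_t$ lies on $\omega$, and $\omega$ avoids the recent past of $t$. Let $m_0(\omega)=1$ if $\omega\subset V$ and $\omega$ meets $\Gamma(P)$, and let $m_0(\omega)=0$ otherwise. Considering first hitting times shows that $m\ge m_0$. Put
$$I=\sum_{\omega\text{ small}}(m(\omega)-m_0(\omega))\Lambda(\omega).$$
By (F1),
$$W_V(\Gamma(P))\,e^{I}\lesssim\prod_{\gamma\subset\Gamma(P)}W^{\rm loc}(\gamma).\tag{5}$$
With (4), this gives $\mathbb E\,e^I\lesssim1$. So $I=O(\log n)$ except with probability $n^{-\alpha}$.

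It remains to bound $\sum e(Q)$ in terms of $I$. Take pairwise unlinked points $p_0,\dots,p_{e(Q)}$ in a test square $Q$. Let $\omega$ be a loop in $2Q\setminus Q$ winding around $Q$. This loop is small.

Suppose first that $2Q$ contains no node. The arc through each $p_i$ then reaches $\omega$ within $2Q$. At most one $p_i$ lies on $\partial S$, and in that case $m_0(\omega)=0$.

For each other $p_i$, start at the time when its arc reaches $\omega$. Jump backward to a vertex of $\omega$ in the recent past, and repeat for as long as possible. This ends at a pair counted by $m(\omega)$. The stretch of arc traversed stays within distance $\max_{2Q}g$ of $2Q$. Two points leading to the same pair would therefore be linked. So $m(\omega)-m_0(\omega)\ge e(Q)$.

There are $O(\log n)$ test squares for which $2Q$ contains a node. For these, discard the boundedly many $p_i$ lying on $\partial S$ or on arcs contained in $2Q$. The same argument gives $m(\omega)-m_0(\omega)\ge e(Q)-O(1)$.

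The loops used for each square have mass $\Omega(1)$ by (F2), and each loop is used for $O(1)$ squares. Thus $\sum e(Q)=O(I+\log n)$. ∎

**Lemma 9.** *Let $P$ be tempered and $\alpha$ fixed. There is a deterministic $\rho\le\rho_0$, with $\rho=\Omega(\rho_0)$, such that the points within $100\rho$ of $H$ have area at most $\theta N$, except with probability $n^{-\alpha}$.*

*Proof.* Mark an arc each time it moves more than $5\rho_0$ from its previous mark. The marks are pairwise unlinked for the constant gauge $\rho_0$, and $O(\log n)$ test squares cover $S$. By Lemma 8, we may assume that each arc has at most $J\log n$ marks, for a constant $J$.

Divide a walk into stages, each ending when the walk has moved distance $20\rho_0$. A decorated walk stays within $7\rho_0$ of the latest mark. So it has at most $J\log n+1$ stages.

Put $r=\rho_0/d$ for a large constant $d$, and tile the plane by squares of side $r$. In one stage, simple random walk hits a tile at distance $s=O(\rho_0)$ with probability
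$$O\big(\log(2+\rho_0/(s+r))/\log d\big)$$
[11, Section 6.4]. So from any start it visits $O(d^2/\log d)$ tiles in expectation. By the strong Markov property, this count has an exponential tail on the same scale.

Fix $\theta'>0$. Let $\mathcal A$ be the event that the first $J\log n+1$ stages visit more than $\theta'N/r^2=\theta'd^2\log n$ tiles. A Chernoff bound gives
$$\Pr(\mathcal A)\le\exp\big(O(J\log n)-\Omega(\theta'\log d\,\log n)\big),$$
with constants independent of $d$.

Let $T$ be the exit time from $[-n,2n]^2$. The arcs that have at most $J\log n$ marks and meet this many tiles have total $W^{\rm loc}$-weight at most
$$\sum_x\mathbb E_x[T;\mathcal A]\lesssim\max_x{\Pr}_x(\mathcal A)^{1/2}.$$
By (4) and (5), such an arc occurs with probability below $n^{-\alpha-1}$ once $d$ is large. Take $\theta'$ small and $\rho=r/100$. ∎

## 5. Opening the necks

Think of the districts as colours. Fix $\rho$ as in Lemma 9. For a cell centre $x$, define the gauge $g_x(z)=1+|z-x|/100$.

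A *neck* of a partition is a pair of non-lattice points $p,q\in\partial U$, for some union $U$ of its parts, that are not joined in $\partial U$ by a path of diameter at most $6\rho$. The *local scale* of the partition is the 1-Lipschitz function
$$\ell(z)=\min\Big\{\rho,\ \inf_{\text{necks }(p,q)}\big(|z-p|+|p-q|\big)\Big\}.$$

**Lemma 10.** *Let $P$ be a plan with $\sum e(Q)=O(\log n)$ for the constant gauge $\rho$ and for every $g_x$. There is a random sequence of boundedly many size-preserving moves from $P$ to a plan $P^*$. There is also a partition $P^\circ$ into $k$ connected parts, with local scale $\ell$, such that:*

*(a) all their boundaries are subnetworks of $\Gamma(P)\cup H'$, where $H'$ is tempered in $V\setminus\Gamma(P)$;*

*(b) colours change only within distance $\sqrt n$ of $H=\Gamma(P)\cup\partial S$;*

*(c) $\ell\ge n^{0.1}$ everywhere;*

*(d) for each set of colours, its unions $U^\circ$ in $P^\circ$ and $U^*$ in $P^*$ differ only at points $z$ with $\mathrm{dist}(z,\partial U^\circ)\le\ell(z)/100$.*

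*Proof.* We surround the troublesome points by annuli and give the inside of each annulus a single colour. This produces $P^\circ$. Adding bumps to restore the sizes produces $P^*$.

**Step 1: centres.** For the gauge $\rho$, some dyadic radius in $[n^{0.15},n^{0.2}]$ has only $O(1)$ test squares with $e(Q)>0$. By (∗), we can choose a bounded set $X$ of cell centres next to $H$ with the following property. Every node, and every $\rho$-unlinked pair at distance at most $n^{0.1}$, lies within $3n^{0.2}$ of $X$.

**Step 2: annuli.** A *crossing* of an annulus is a subarc joining its two boundary squares through its interior. Define the *load* of a dyadic scale $t$ by summing two quantities over $x\in X$:

- the number of crossings of $\{t<|z-x|<2t\}$;
- the sum of $e(Q)$ over the $g_x$-test squares meeting $\{t/2\le|z-x|\le4t\}$.

Points at radius $3t/2$ on different crossings are $g_x$-unlinked. So the first quantity is at most the second plus $O(1)$. The total load of the scales in $[n^{0.3},n^{0.4}]$ is therefore $O(\log n)$.

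Hence there is a constant integer $J$ such that the average load is at most $J$ on every interval $\mathcal I$ containing at least half of these scales. Call a scale *quiet* if its load is at most $20J$.

Let $M$ be a large integer, chosen below in terms of $J$ only. Take $|\mathcal I|$ divisible by $M^{10JM}$. For $h=M^i$, divide $\mathcal I$ into blocks of $h$ scales. Each block defines an annulus around each $x\in X$. Let $v_i$ be $h$ times the total number of crossings of all these annuli.

The sequence $v_i$ is nonincreasing, and $v_0\le J|\mathcal I|$. So $v_i-v_{i+1}\le|\mathcal I|/(10M)$ for some $i<10JM$. Fix this $i$, and consider the blocks of $Mh$ scales. Discard a block in any of three cases.

- For some $x$, one of its $M$ sub-blocks has more crossings than the block itself. Such a block contributes at least $h$ to $v_i-v_{i+1}$, so this discards at most a tenth of the blocks.
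- Its average load exceeds $10J$. This discards at most another tenth.
- A distance between two points of $X$ is within a factor 10 of its range of radii. This discards $O(1)$ blocks.

Choose a remaining block. Let $t_0>\dots>t_M$ be the radii bounding its sub-blocks. Any two points of $X$ are closer than $t_M/10$ or farther than $10t_0$. Keep one centre $x$ from each cluster. The squares $Q(x,t_0)$ are disjoint, and we treat them one at a time.

The annulus $\{t_M<|z-x|<t_0\}$ contains no node. Call its crossings *strands*, and let $j$ be their number. Each of its $M$ rings also has exactly $j$ crossings. This has two consequences.

- Only strands enter the *middle* $\{t_{M-1}\le|z-x|\le t_1\}$.
- Strands are nearly monotone. Oriented inward, a strand that reaches radius $t_l$ never returns to $t_{l-1}$.

At least half of the scales in the block are quiet, so $j\le20J$. Points of different strands in the middle are $g_x$-unlinked. The block has bounded total load, so by (∗) such points are $\Omega(t_M)$ apart. At a quiet scale $t$, they are at least $\kappa t$ apart throughout $t/2\le|z-x|\le4t$, where $\kappa\in(0,1/10)$ depends only on $J$.

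If $j=0$, then $Q(x,t_1)$ already has one colour, since districts are large and connected. We then do nothing at $x$. Otherwise $j\ge2$, because the boundary of a district is a union of cycles.

**Step 3: tiles.** The strands divide the annulus into sectors. At most one sector is on the exterior side of $\partial S$. Discard it, and list the others consecutively. If none was discarded, start the list anywhere.

Select a decreasing sequence of quiet scales. They should be at least $q$ rings from each other and from the two ends, where $q\ge20$ is large in terms of $\kappa$. Assign them in order: one to each sector at level 0, then one spare, then one to each sector at level 1, then one spare, and so on through level $j+1$. At least half of the rings contain a quiet scale. So this is possible when $M$ is large in terms of $J$.

For each sector and level, let $t$ be the assigned scale. Use (F3) to run a closed walk once around $\{t<|z-x|<2t\}$, based at a vertex of a strand. One of its excursions between strands crosses the given sector from one bounding strand to the other. Its loop erasure is a *crosscut*. By Lemma 4, the crosscuts together are tempered in $V\setminus\Gamma(P)$.

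By near-monotonicity, the ends of the crosscuts occur along each strand in the order of their scales. Cut the strands at these ends. Call the resulting segments and the crosscuts *pieces*. Then:

> (∗∗) In the middle, pieces with no common endpoint are $\Omega(t_M)$ apart.

For two crosscuts, two segments of one strand, or a crosscut and a bounding strand of its sector, this follows from the radii and near-monotonicity. In the other cases it follows from the separation of strands.

The *level-$i$ tile* of a sector is the region between its crosscuts of levels $i$ and $i+1$. Each tile is a Jordan domain of one colour. Tiles of the same level in neighbouring sectors share a segment.

Let $E_i$ be the Jordan domain inside the level-$i$ crosscuts. Its boundary consists of these crosscuts, the strand segments between their ends, and possibly part of $\partial S$. Away from $\partial S$, this boundary has level-$i$ tiles on the inside and level-$(i-1)$ tiles on the outside.

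**Step 4: recolouring.** We proceed in stages $i=1,2,\dots$. Before stage $i$, all tiles of level at least $i-1$ in any one sector have the same colour. A *run* is a maximal interval of the list of sectors on which this colour is constant.

Suppose there are at least two runs. The level-$i$ tiles of each run lie in one monochromatic component of $E_i$. By planarity, these components induce a noncrossing partition of the runs. Consecutive runs lie in different classes.

Some class is a singleton. This is clear if no two runs share a class. Otherwise take a closest pair that do; every run between them is a singleton.

Let $R$ be the component of a singleton run, and let $A$ be its colour. Give $R$ the colour $B$ of a neighbouring run.

The set $B\cup R$ is connected. The cells of $A\setminus R$ adjacent to $R$ lie in the level-$(i-1)$ tiles of the run. Those tiles form a connected subset of $A\setminus R$, so $A\setminus R$ is connected too. The invariant is preserved, and the number of runs falls.

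After fewer than $j$ stages, one run remains. All of $E_j$ then has one colour, since any other district meeting it would be trapped inside it. Doing this at every centre defines $P^\circ$. All changes lie in the squares $Q(x,t_5)$, and each $S\cap Q(x,t_{M-5})$ now has one colour.

**Step 5: restoring sizes.** At stage $i$, let $\xi$ be the strand between the chosen runs of colours $A$ and $B$. Let $T$ be the level-$(i-1)$ tile of colour $B$ beside $\xi$. Let $t$ be the spare scale between levels $i-1$ and $i$.

The contour $|z-x|=3t/2$ crosses $T$ from $\xi$ to another strand. So it contains a point $z\in T$ at Euclidean distance $\kappa t/10$ from $\xi$. Since $t$ is quiet, the cell outside $T$ nearest to $z$ lies just across $\xi$. It has colour $A$.

We have $R\subset E_i\subset Q(x,2^{4-q}t)$. Also $|R|\ge C_0$, because $R$ contains a tile. For $q$ large, Lemma 6 gives a bump $Y\subset T$ with $|Y|=|R|$ and diameter at most $\kappa t/10^4$.

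Give $Y$ to $A$ at the same time as giving $R$ to $B$. Both districts stay connected and keep their sizes, so this is a move. Later stages use only tiles of level at least $i$, so the bump does not affect them. These moves define $P^*$. Property (b) is clear, and (a) follows from Lemma 4.

Within distance $\kappa t/10$ of $Y$, the boundary of $P^\circ$ lies on a single piece of $\xi$. Two points on one piece do not form a neck. So $\ell\ge\kappa t/10$ on $Y$. If $Y$ changes a union of colours, that union contains exactly one of $A$ and $B$, and this piece lies on its boundary in $P^\circ$. This proves (d).

**Step 6: no narrow necks remain.** Let $U$ be a union of parts of $P^\circ$. Let $p,p'\in\partial U$ be non-lattice points with $|p-p'|\le n^{0.1}$. We show that they do not form a neck.

If $|p-x|<t_{M-3}$ for some centre $x$, there is only one colour nearby. So both points lie on a short piece of $\partial S$ contained in $\partial U$.

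If $t_{M-3}\le|p-x|\le t_3$, then by (∗∗) their pieces coincide or share an endpoint. Both pieces lie in $\partial U$, and their union has diameter at most $2t_0<\rho$.

Otherwise both points lie outside all the squares $Q(x,t_5)$. By Step 1, they were linked in $P$ by a subarc $\gamma$ of diameter at most $5\rho$, with no branch point. If $\gamma\subset\partial S$, it has diameter at most $n^{0.1}$ and is unaffected. If not, we claim that each recolouring keeps $p$ and $p'$ joined by a boundary path with no branch point.

Consider the recolouring of a component $R$. Its boundary consists of edges of the current boundary and a *mouth*, namely the path along $\partial E_i$ separating $R$ from $A\setminus R$. The interior of the mouth avoids the current boundary.

If $\gamma$ meets $\partial R$, it must follow $\partial R$ from one end of the mouth to the other, because it has no branch point. For the same reason, a single colour lies across this portion of $\gamma$ from $R$. Both neighbours of the run have that colour, so it is $B$. Recolouring then replaces this portion of $\gamma$ by the mouth and creates no branch point. This proves the claim.

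All replacements occur in squares $Q(x,t_5)$ that $\gamma$ meets. So the final path has diameter at most $6\rho$. It has no branch point and starts on $\partial U$, so it lies in $\partial U$. This proves (c). ∎

## 6. A route to the standard system

**Proposition 11.** *For every $\alpha$, there are $L\lesssim1$, random plans $P^0,\dots,P^L$ with $P^0\sim\pi$, and an event $\mathcal G$ of probability at least $1-n^{-\alpha}$, such that:*

1. *on $\mathcal G$, consecutive plans are equal or differ by a move;*
2. *$\Pr(P^i=P,\ \mathcal G)\lesssim\pi(P)$ for all $i$ and $P$;*
3. *given $\mathcal G$ and $P^0$, the plan $P^L$ has law $\nu$.*

*Proof.* By (3), $P^0$ is tempered. Apply Lemma 9 to it. Then apply Lemma 8 for the gauge $\rho$ and all $N$ gauges $g_x$. When their conclusions hold, apply Lemma 10. All the resulting partitions are tempered, by Lemma 4. Finally, apply Lemma 8 to $P^\circ$ with gauge $\rho$.

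Use error exponent $\alpha+3$ throughout, and let $\mathcal G$ be the event that all these conclusions hold. Nothing below can fail on $\mathcal G$.

**A mesh.** A neck of $P^\circ$ is a $\rho$-unlinked pair. So by (∗), for dyadic $1\le r\le\rho/200$, the area of $\{\ell\le r\}$ is $O(r^2)$ times the number of test squares of radius $8r$ with $e(Q)>0$. Summing over $r$ gives
$$\int_S\ell^{-2}=O(\log n).$$

Subdivide $S$ dyadically until each square has side at most $1/2000$ of the value of $\ell$ at its centre. Neighbouring squares have comparable sizes. Join the centre of each square to the vertices on its boundary. This gives a mesh of $S$ whose triangles have diameter comparable to $\ell$ and at most $\ell/1000$. Since $\ell\ge n^{0.1}$, it remains a mesh after boundedly many bounded subdivisions or affine maps of bounded distortion.

**Connected interiors.** Number the colours so that the union $U_j^\circ$ of the first $j$ parts of $P^\circ$ is connected for every $j$. Let $U_j^*$ be the corresponding union in $P^*$, and let $a_j$ be the district sizes in $P^*$.

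Let $\mathcal N_j$ be the union of the closed triangles containing a point $z$ with $\mathrm{dist}(z,\partial U_j^\circ)\le\ell(z)/100$. Call a point of $S$ *far* if its distance from $\Gamma(P^0)\cup\partial S$ exceeds $100\rho$. By Lemma 10(b), far points keep their colours and are at least $99\rho$ from $\partial U_j^\circ$.

We claim that all far points of $U_j^\circ$ lie in one component $O_j$ of $\mathbb R^2\setminus\mathcal N_j$. Otherwise a simple closed polygon in $\mathcal N_j$ separates two of them, say $x$ and $y$.

Take finely spaced points $z_i$ around this polygon. Choose non-lattice points $p_i\in\partial U_j^\circ$ with $|p_i-z_i|\le\ell(z_i)/50$. Then $|p_i-p_{i+1}|<\ell(p_i)$, so $(p_i,p_{i+1})$ is not a neck. Join each such pair in $\partial U_j^\circ$ by a path of diameter at most $6\rho$.

The resulting closed curve is homotopic to the polygon by a homotopy that moves points at most $10\rho$. So it has different winding numbers around $x$ and $y$. But it lies in $\partial U_j^\circ$, and the interior of $U_j^\circ$ is connected. This contradiction proves the claim.

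Inside $U_j^\circ$, the distance to $\partial U_{j+1}^\circ$ is at least the distance to $\partial U_j^\circ$. With Lemmas 9 and 10(d), this gives
$$O_j\subset O_{j+1},\qquad O_j\subset U_j^*,\qquad |O_j|\ge a_1+\dots+a_j-\theta N.$$
The set $U_j^*$ is connected, since $O_j$ meets each of its districts.

**Making islands.** For $j=2,\dots,k$ in turn, choose a band
$$F_j\subset O_j\setminus(F_2\cup\dots\cup F_{j-1}),\qquad a_j+\theta N\le|F_j|\le a_j+2\theta N,$$
subdividing the mesh each time. This is possible for three reasons. Removing disjoint closed discs leaves $O_j$ connected. The remaining area is at least $a_j+\lambda N-2k\theta N$. The area of a band grows in steps of $O(\rho_0^2)$.

Now make $k-1$ moves, with district 1 as the sea. Move $j$ merges the sea with district $j$ and draws an island $I_j$ of $a_j$ cells in $F_j$. The new sea is $U_j^*\setminus(I_2\cup\dots\cup I_j)$. It is connected and has $a_1$ cells.

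Each move erases boundary edges, and then adds a curve that is tempered in a set disjoint from the remaining boundary. By Lemma 4, all these plans are tempered. We have reached a system.

**Reaching the right side.** Take the standard stripes for the sizes $a_j$. For each $j$ in turn, choose a shortest chain of triangles outside the current plots, from an edge of $F_j$ to an edge on the right side of $S$ in stripe $j$. Add the band through this chain with $\eta=1/3$ to $F_j$, and subdivide the mesh.

The plots remain disjoint closed discs, each meeting $\partial S$ in at most one interval. Their complement therefore stays connected, so the next chain exists. The enlarged system is compatible with the old one.

**Sliding.** Let $R_j$ be the union of the mesh triangles meeting stripe $j$. Define
$$\varphi_s(x,y)=(sx,y),\qquad\psi_s(x,y)=(n-(1-s)x,\,y).$$
These maps agree on the right side of $S$. Their images of the mesh therefore fit together along the line $x=sn$. Decrease $s$ in steps of at most $1/n$, using the following plots:

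- $\varphi_s(F_j)$, from $s=1$ to $s=1-\theta/2$;
- $\varphi_s(F_j)\cup\psi_s(R_j)$, from $s=1-\theta/2$ to $s=\theta/2$;
- $\psi_{\theta/2}(R_j)$, followed by the standard plot.

Each is connected through mesh edges and has area at least $(1-\theta/2)(a_j+\theta N)\ge a_j+\theta N/2$. The maps have bounded distortion on these ranges. Consecutive systems are compatible. Indeed, plots with different indices are disjoint, a step moves points by less than the margin 10 in the definition of a core, and the stripes are separated. So $O(n)$ moves bring us to a standard system.

**Adjusting sizes.** Let $a'$ be the size vector defining $\nu$. If $a\neq a'$, some transfer of one unit between the sea and an island reduces $\sum_{j\ge2}|a_j-a_j'|$ and keeps all sizes allowed.

To see this, suppose $a_j>a_j'$ for some island; the other case is symmetric. If $a_1<s_+$, transfer a unit from island $j$ to the sea. If $a_1=s_+$, some island is below its target and $a_1>s_-$, so transfer a unit from the sea to that island.

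Standard systems differing by one such transfer are compatible. After $O(N)$ further moves and one fresh redraw of all islands, the plan has law $\nu$, independently of the past.

Pad the route to a deterministic length. Every plan on it is tempered, so property 2 follows from (3). ∎

## 7. Proof of Theorem 1

Write
$$\mathcal E(f)=\tfrac12\sum_{P,P'}\mu(P)K(P,P')(f(P)-f(P'))^2.$$

**Step 1: a Poincaré inequality with small error.** We show that for every $\alpha'$ there is $C'$ such that
$$\mathrm{Var}_\mu f\le n^{C'}\mathcal E(f)+n^{-\alpha'}\|f\|_\infty^2.\tag{6}$$
This plays the role of the $s$-conductance of Lovász and Simonovits [12].

A *block* $\beta$ is the set of plans containing $k-2$ given districts whose complement is connected. Each move takes place in exactly one block. Write $\mathrm{Var}_\beta$ for variance under $\pi(\cdot\mid\beta)$.

Apply Proposition 11 with an exponent $\alpha''$. By property 3,
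$$\mathrm{Var}_\pi f\le\mathbb E\big[(f(P^0)-f(P^L))^2;\mathcal G\big]+4n^{-\alpha''}\|f\|_\infty^2.$$
Apply Cauchy–Schwarz along the route, and compare both ends of each move with the mean of $f$ on its block. Property 2 gives
$$\mathbb E\big[(f(P^0)-f(P^L))^2;\mathcal G\big]\lesssim\sum_\beta\pi(\beta)\mathrm{Var}_\beta f.$$

Let $P_\beta$ be the partition into $k-1$ parts obtained by merging the two variable districts of $\beta$. Put
$$q_\beta=\sum_{P\in\beta}w(P)/w(P_\beta).$$
Admissibility gives $K(P,P')\ge n^{-b}q_\beta\,\pi(P'\mid\beta)$ for distinct $P,P'\in\beta$. Hence
$$\sum_\beta q_\beta\,\pi(\beta)\mathrm{Var}_\beta f\lesssim\mathcal E(f).$$
By (2), Lemma 3 and $Z\gtrsim1$, we also have, for every $\delta>0$,
$$\sum_{\beta:\,q_\beta<\delta}\pi(\beta)\le\frac{\delta}{Z}\sum_\beta w(P_\beta)\lesssim\delta.$$
Therefore
$$\sum_\beta\pi(\beta)\mathrm{Var}_\beta f\lesssim\delta^{-1}\mathcal E(f)+\delta\|f\|_\infty^2.$$
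Since $\mathrm{Var}_\mu\le n^b\mathrm{Var}_\pi$, inequality (6) follows by taking $\alpha''$ large and then $\delta$ a sufficiently small inverse power of $n$.

**Step 2: warm starts.** Suppose the initial density with respect to $\mu$ is at most $n^c$. Then the density $h_t$ at time $t$ is also at most $n^c$. The holding probability places the spectrum of $K$ above $-1+n^{-b}$. So
$$\mathrm{Var}_\mu h_t-\mathrm{Var}_\mu h_{t+1}\ge n^{-b}\mathcal E(h_t).$$
Some $t<T$ therefore has $\mathcal E(h_t)\le n^{2c+b}/T$. The variance is nonincreasing, so (6) gives
$$\mathrm{Var}_\mu h_T\le n^{C'+2c+b}/T+n^{2c-\alpha'}.$$
Thus every polynomially warm start reaches every inverse-polynomial accuracy in polynomial time.

**Step 3: individual starts.** We use regeneration, as in [13]. Let $\Sigma$ be the support of $\nu$. Since $\nu\lesssim\mu$, we have $\mu(\Sigma)\gtrsim1$.

From a plan in $\Sigma$, consider replacing one island by an island $I$ in the same plot. Let $H$ be the boundary of the other islands. By admissibility, Lemma 3 and (1), this has probability $\gtrsim W_{V\setminus H}(\partial I)$. By Lemma 7, that is $\gtrsim$ the probability of $I$ under $\nu$. If the island is unchanged, the holding probability gives the same conclusion. Replacing all islands in order gives
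$$K^{k-1}(P,\cdot)\ge p\,\nu\qquad(P\in\Sigma)$$
for some $p\gtrsim1$.

By Step 2, choose $T\lesssim1$ such that every initial law bounded by $n^{\alpha+1}\mu$ gives $\Sigma$ mass at least $\mu(\Sigma)/2$ at time $T$. Write
$$K^{T+k-1}(P,\cdot)=p\,K^T(P,\Sigma)\,\nu+R(P,\cdot),\qquad R\ge0.$$

We have $\mu R^m\le\mu$ for all $m$. As long as $\mu R^m$ has mass above $n^{-\alpha-1}$, its normalization is bounded by $n^{\alpha+1}\mu$. One more application of $R$ then multiplies its mass by at most $1-p\mu(\Sigma)/2$. So for some $m\lesssim1$, the mass is at most $n^{-\alpha-1}$.

For each $P$, the law $K^{m(T+k-1)}(P,\cdot)$ equals $R^m(P,\cdot)$ plus a nonnegative combination of laws $\nu K^i$. Since $\nu\lesssim\mu$, Step 2 brings all these laws within $n^{-\alpha-1}$ of $\mu$ in polynomially many further steps.

Averaging over $P\sim\mu$, the total variation distance is then at most $2n^{-\alpha-1}\le n^{-\alpha}$. It cannot increase afterward. ∎
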